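\documentclass[12pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Hd}{\mathcal{H}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\TO}{\mathrm{TOP}/\mathrm{O}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim}{Claim}
\newcommand{\thmlabel}{}
\newtheorem*{innerthm}{\thmlabel}
\newenvironment{introthm}[1]{\renewcommand{\thmlabel}{#1}\begin{innerthm}}{\end{innerthm}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[The Hauptvermutung for differentiable homeomorphisms]{The Hauptvermutung fails for twice differentiable homeomorphisms}
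\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Scharlemann and Siebenmann proved that a $C^\infty$ homeomorphism between smooth manifolds of dimension at least five is isotopic to a PL homeomorphism, even if its derivative is singular. We prove that this fails for $C^1$ and $C^2$ homeomorphisms. In fact, for every $r<5/2$, every homeomorphism between closed smooth manifolds of dimension at least five is a uniform limit of $C^r$ homeomorphisms. For the proof we put each smooth structure in a normal form along a triangulation, and then fold the triangulation at all scales. We also show that the exponent $5/2$ is optimal unless some smoothing of $S^1\times S^3$ has nonzero Rohlin invariant.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Motivation and background}
By a \textit{$C^r$ homeomorphism} between smooth manifolds we mean a homeomorphism of class $C^r$, where $C^r$ is the H\"older class if $r$ is not an integer. Nothing is required of the inverse, so the derivative may be singular, as it is for $x\mapsto x^3$.

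A smooth manifold has a canonical PL structure. The Hauptvermutung for a homeomorphism $h:M\to N$ is the assertion that $h$ is isotopic to a PL homeomorphism. In dimensions $n\geq5$, Kirby and Siebenmann \cite{KS} showed that it holds exactly when a class $\kappa(h)\in H^3(M;\Z/2)$ vanishes, and that this class can be nonzero.

Scharlemann and Siebenmann \cite{SS1,SS2} discovered that in these dimensions the Hauptvermutung is true for $C^\infty$ homeomorphisms. The reason is Sard's theorem, and four derivatives are enough for it (Remark \ref{four}). In the other direction, Sullivan \cite{Su} proved that every homeomorphism can be approximated by bi-Lipschitz ones, so the Hauptvermutung is false for Lipschitz homeomorphisms. The range in between is the subject of this paper.

\begin{question}
Does the Hauptvermutung hold for $C^1$ homeomorphisms? If not, how many derivatives does it need?
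\end{question}

We know of no earlier answer for $C^1$, $C^2$ or $C^3$. There are recent positive results under hypotheses which also constrain the inverse. Zhang \cite{Zh} treats homeomorphisms that, along with their inverses, are locally differences of convex maps. McMillan \cite{Mc} treats quasiconformal maps of small dilatation.

\subsection{Results and methods}
The answer to the first question is no. Two derivatives impose no topological restriction at all.

\begin{introthm}{Theorem \ref{main}}
Let $M,N$ be closed smooth manifolds of dimension $n\geq5$ and let $r<5/2$. Every homeomorphism $M\to N$ is a uniform limit of $C^r$ homeomorphisms that are isotopic to it.
\end{introthm}

In particular, for each $n\geq 5$ there is a $C^2$ homeomorphism onto the torus $T^n$ from a smooth manifold which is not PL homeomorphic to $T^n$ (Corollary \ref{tori}). Any improvement of the exponent would have a consequence in dimension four.

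\begin{introthm}{Theorem \ref{sharp}}
Suppose that the Hauptvermutung fails for a $C^{5/2}$ homeomorphism between closed smooth manifolds of dimension at least five. Then some smooth manifold homeomorphic to $S^1\times S^3$ has nonzero Rohlin invariant.
\end{introthm}

A conjecture of Furuta and Ohta implies that there is no such manifold; see \cite{RS}. Granting this, the Hauptvermutung holds for $C^r$ homeomorphisms if and only if $r\geq 5/2$. We do not prove the four-dimensional statement, so the optimality of $5/2$ is conditional. Theorem \ref{main} is unconditional.

The proof of Theorem \ref{main} has three ingredients.
\begin{itemize}
\item \textit{Smoothing with bounded geometry.} If the smoothing obstruction of a uniform homeomorphism vanishes, then the homeomorphism can be smoothed with uniform bounds on all derivatives. This rests on the finiteness of the groups $\pi_k(\TO)$.
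\item \textit{Adapted atlases.} Up to isotopy, every smooth structure on a triangulated manifold has one chart for each simplex, with scale-invariant estimates on the transition maps. The chart of a simplex commutes with translations in all but $a\leq2$ of the directions of that simplex.
\item \textit{Folding.} A map with scale-invariant estimates off $\R^a\subset\R^{a+q}$ becomes $C^r$ after composition with a homeomorphism of the source, provided that $ar<a+q$.
\end{itemize}
Only simplices of codimension $q\geq3$ have to be folded, and smoothing theory needs $a+q\geq5$. The worst case is $(a,q)=(2,3)$, which gives the exponent $5/2$.

The folding is a higher-dimensional relative of Whitney's counterexample \cite{Wh} to Sard's theorem in low regularity. Gaining differentiability by making a singular set fractal is an idea used for quasiregular maps by Bonk and Heinonen \cite{BH} and by Kaufman, Tyson and Wu \cite{KTW}. A single fold is of the kind familiar from expanding embeddings of rectangles \cite{Gu}. Obtaining uniform bounds from finite lists of local models is the method of Carleson and of Tukia and V\"ais\"al\"a \cite{TV}; for surgery with bounded geometry see Attie \cite{At}. The compatibility of our charts is analogous to Mather's control data \cite{Ma}, and commuting flows near strata are used by Zimhony \cite{Zi} to assemble smooth maps by descending induction.

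\subsection{Outline}
Section \ref{bounded_section} recalls smoothing theory and proves its version with bounded geometry. Adapted atlases are constructed in Section \ref{atlas_section}, and the model folding map in Section \ref{fold_section}. Section \ref{main_section} combines them to prove Theorem \ref{main}. Section \ref{sharp_section} treats the exponent $5/2$.

\section{Smoothing with bounded geometry}\label{bounded_section}
``Near $F$'' means on a neighbourhood of $F$. We write $A\asymp B$ if $A/B$ lies between two positive constants, and $\std$ for the standard smooth structure of a Euclidean space.

Let $U$ be a topological manifold without boundary. A \textit{concordance rel $F$} between two smooth structures on $U$ is a smooth structure on $U\times[0,1]$ which restricts to them at the two ends and is a product near $F\times[0,1]$. Isotopies fixed near $F$ give concordances rel $F$.

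Let $\T$ be the degree zero term of the cohomology theory represented by $\TO$. Two structures $\Sigma,\Sigma'$ which agree on an open set $U_0$ give two vector bundle structures on the stable tangent microbundle, and hence a difference class
\[
\Delta(\Sigma,\Sigma')\in\T(U,U_0).
\]
This class is additive and invariant under concordance. It is natural for restrictions and for products with a smooth manifold. For $F$ closed, $\T(U,F)$ denotes the limit over the neighbourhoods of $F$.

\begin{thm}[{\cite[I.4.1, IV.10.1 and V.5]{KS}}]\label{ks}
Let $\Sigma$ be a smooth structure on $U$, where $\dim U\geq5$, and let $F\subset U$ be closed.
\begin{enumerate}
\item The map $\Sigma'\mapsto\Delta(\Sigma,\Sigma')$ is a bijection from the concordance classes rel $F$ of structures equal to $\Sigma$ near $F$ onto $\T(U,F)$.
\item Let $\Sigma'$ be concordant to $\Sigma$ rel $F$, let $D$ be closed, let $V\supset D$ be open and let $\varepsilon:U\to\R_{>0}$ be continuous. There is an $\varepsilon$-isotopy, fixed near $F$ and outside $V$, from the identity to a homeomorphism $\alpha$ such that $\alpha^*\Sigma'$ equals $\Sigma$ near $F\cup D$ and is concordant to $\Sigma$ rel $F\cup D$.
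\item The groups $\pi_k(\TO)$ are finite, and they vanish for $k\leq2$.
\end{enumerate}
\end{thm}

\begin{cor}\label{extend}
Let $\Sigma^*$ be a smooth structure on $U$, where $\dim U\geq 5$, and let $U_0$ be an open set containing the closed set $F$. A structure on $U_0$ which is concordant to $\Sigma^*|_{U_0}$ rel $F$ extends to a structure on $U$ which is concordant to $\Sigma^*$ rel $F$.
\end{cor}
\begin{proof}
Apply Theorem \ref{ks}(2) on $U_0$, with $D=U_0$ and with $\varepsilon$ at most half the distance to $U\setminus U_0$. Extend the isotopy by the identity and pull back $\Sigma^*$.
\end{proof}

\begin{thm}[{\cite[Theorem 5.1]{EK}}]\label{ek}
Let $U$ be an open subset of a manifold $X$, let $C\subset U$ be compact, and let $D'$ be a neighbourhood of a closed set $D\subset X$. Every embedding $e:U\to X$ sufficiently close to the inclusion in the compact-open topology admits an isotopy of embeddings $e_t$ with $e_0=e$ and $e_1|_C=\id$.

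The isotopy depends continuously on $e$, is constant outside a fixed compact subset of $U$, and is constant if $e$ is the inclusion. If $e=\id$ on $D'\cap U$, then $e_t=\id$ on $D\cap U$.
\end{thm}

\subsection{Uniform homeomorphisms}
\begin{definition}
A smooth $n$-manifold $X$ with a complete metric has \textbf{bounded geometry} if it is equipped with charts $k_x:(-1,1)^n\to X$, one for each $x\in X$ and with $k_x(0)=x$, such that:
\begin{enumerate}
\item The $k_x$ are uniformly bi-Lipschitz.
\item The image of $k_x$ contains a ball of fixed radius about $x$.
\item The transition maps have uniformly bounded derivatives of each order.
\end{enumerate}
A homeomorphism between such manifolds is \textbf{uniform} if it and its inverse are uniformly continuous. It is \textbf{bounded on $A$} if in addition it is a diffeomorphism near $A$ and, in these charts, its derivatives of each order and the inverse of its first derivative are bounded on $A$. If $A=X$ we call it a \textbf{bounded diffeomorphism}.
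\end{definition}

\begin{prop}\label{uniform}
Let $h:X\to Y$ be a uniform homeomorphism between manifolds of bounded geometry of dimension $n\geq5$. Suppose that $h^*\Sigma_Y$ is concordant to $\Sigma_X$ rel a compact set $C_0$.

Then for every $\varepsilon>0$ there is a bounded diffeomorphism within distance $\varepsilon$ of $h$ which equals $h$ on $C_0$.
\end{prop}
\begin{proof}
Write $I(\rho)=(-\rho,\rho)^n$ and $\bar I(\rho)$ for its closure. We may assume that $\varepsilon$ is small. Restrict the charts of $X$ to a small fixed cube and rescale them. We may then assume that they are defined on $I(10)$, and that every map within $\varepsilon$ of $h$ sends $k_x(I(10))$ into the chart of $Y$ at $h(x)$.

Choose a uniformly separated set $\{x_i\}$, with charts $k_i$, such that the sets $k_i(\bar I(1))$ cover $X$. By a volume count each $k_i(I(10))$ meets a bounded number of the others. So we can colour the indices with finitely many colours in such a way that these sets are disjoint within each colour.

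For a closed set $C$, let $C^\eta$ be its closed $\eta$-neighbourhood. Call a uniform homeomorphism $g$ \textit{good along $C$} if, for some $\eta>0$, it is bounded on $C^\eta$ and $g^*\Sigma_Y$ is concordant to $\Sigma_X$ rel $C^\eta$. The map $h$ is good along $C_0$. It therefore suffices to apply the following claim once for each colour.

\begin{claim}
Let $g$ be good along $C\supset C_0$ and at distance less than $\varepsilon$ from $h$. Let $D=\bigcup k_i(\bar I(1))$, where $i$ runs over one colour. Then there are maps arbitrarily close to $g$ which are good along $C\cup D$ and equal $g$ on $C_0$.
\end{claim}

Let $g_i:I(10)\to\R^n$ be the expression of $g$ in the charts at $x_i$ and $h(x_i)$. Subdivide $\bar I(8)$ by a cubical grid of mesh $\beta$, and let $K_i$ be the union of the cubes which meet $k_i^{-1}(C^{\eta/2})$. Take $\beta$ so small that $K_i^{4\beta}\subset I(9)$ and $k_i(K_i^{4\beta})\subset C^\eta$. There are finitely many possibilities for $K_i$.

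\underline{Reduction to finitely many local forms}:
The $g_i$ and their inverses are equicontinuous, and the $g_i$ have uniformly bounded derivatives on $K_i^{4\beta}$. By the Arzel\`a--Ascoli theorem we can divide the indices into finitely many classes with the following property. In each class $K_i=K$ is fixed, and if $G$ is the local expression of a chosen member, then $e_i=G^{-1}g_i$ is as close as we like to the inclusion, uniformly on $I(9)$ and in $C^1$ on $K^{3\beta}$. We give a class of its own to each of the finitely many indices whose chart meets $C_0$.

Let $\psi$ be a bump function equal to $1$ on $K^{2\beta}$ and supported in $K^{3\beta}$. Then $b_i=\id+\psi\cdot(e_i-\id)$ is a diffeomorphism which is $C^1$-close to the identity and has uniformly bounded derivatives. The embedding $e_ib_i^{-1}$ is the identity on $K^\beta$. Theorem \ref{ek} isotopes it, rel $K$ and within a compact subset of $I(8)$, to an embedding which is the identity on $\bar I(5)$. Write this embedding as $e_ib_i^{-1}a_i$. Then $a_i$ is a homeomorphism supported in $I(8)$ and isotopic to the identity rel $K$.

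The $e_ib_i^{-1}$ form a precompact family of embeddings, and the isotopy depends continuously on the embedding. Hence the $a_i$ and their inverses are equicontinuous. Replace each $g_i$ by $g_ib_i^{-1}a_i$. The resulting map is uniform, close to $g$, unchanged on $C_0$, and good along $C$ with $\eta/3$ in place of $\eta$. We call it $g$ again and choose $\eta$ and the $K_i$ anew. Now the restrictions $G=g_i|_{I(5)}$ belong to a finite list.

\underline{Reduction to finitely many corrections}:
Put $D'=\bigcup k_i(\bar I(2))$. Theorem \ref{ks}(2) gives a homeomorphism $\alpha$ close to the identity, supported in $\bigcup k_i(I(3))$ and fixed near $C^\eta$, such that $(g\alpha)^*\Sigma_Y$ is concordant to $\Sigma_X$ rel $C^\eta\cup D'$. Let $\alpha_i$ be its local expressions, on which we have no uniform control.

Consider the indices with a given pair $(G,K)$. The structures $(G\alpha_i)^*\std$ on $I(5)$ all agree near
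\[
F=(K\cap I(5))\cup\bar I(2)\cup(I(5)\setminus I(4)).
\]
The pair $(I(5),F)$ has finitely many relative cells, so $\T(I(5),F)$ is finite by Theorem \ref{ks}(3). Thus these structures fall into finitely many concordance classes rel $F$. Choose one $\alpha_i$ from each class and use it for all indices of that class. This defines a homeomorphism $\alpha'$ of $X$.

The local concordances fit together, so $(g\alpha')^*\Sigma_Y$ is concordant to $(g\alpha)^*\Sigma_Y$, and hence to $\Sigma_X$, rel $C^{\eta/2}\cup D'$. The map $g\alpha'$ equals $g$ near $C^{\eta/2}$ and has only finitely many local expressions on the cubes $I(5)$. So it is uniform and bounded on $C^{\eta/2}\cup D'$. This set contains a uniform neighbourhood of $C\cup D$, which proves the claim.
\end{proof}

\subsection{Extending across a linear subspace}
Write points of $\R^{a+q}=\R^a\times\R^q$ as $w=(s,y)$. Give
\[
H=\{y\neq0\}
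\]
the Riemannian metric $|dw|/|y|$. The standard structure on $H$ has bounded geometry, with charts obtained by rescaling Euclidean cubes of size comparable to $|y|$.

\begin{prop}\label{fill}
Let $q\geq3$ and $a+q\geq5$. Let $\Sigma$ be a smooth structure of bounded geometry on the metric space $H$, and let $\Sigma^+$ be any smooth structure on $\R^{a+q}$ which extends $\Sigma$.

Then there is a bi-Lipschitz homeomorphism $g$ of $\R^{a+q}$, equal to the identity on $\R^a\times0$, such that $g:(H,\Sigma)\to(H,\std)$ is a bounded diffeomorphism and
\[
\Delta(\Sigma^+,g^*\std)=0\in\T(\R^{a+q},H).
\]
\end{prop}
\begin{proof}
Let $D=0\times D^q$ and let $C_0\subset H$ be a compact neighbourhood of $\partial D$. Since $\R^{a+q}$ is contractible, $\Sigma^+$ is concordant to $\std$. Theorem \ref{ks}(2) gives a homeomorphism $h$, compactly supported in $H$, such that $h^*\std$ is concordant to $\Sigma^+$ rel $C_0$. Apply Proposition \ref{uniform} to $h|_H$ to obtain $g$.

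The map $g$ moves points of $H$ a bounded distance. Hence $|y(g(w))|\asymp|y|$ and $|g(w)-w|=O(|y|)$. So $g$ extends by the identity, and on $H$ the maps $g^{\pm1}$ are locally Lipschitz with a uniform Euclidean constant. Almost every segment misses $\R^a\times 0$, so they are Lipschitz.

The map $h^{-1}g$ is the identity on $C_0$. If $\varepsilon$ was chosen small enough, Theorem \ref{ek} isotopes it, rel a neighbourhood of $\partial D$, to a map which is the identity near $D$. Thus $\Delta(\Sigma^+,g^*\std)$ restricts to zero on $(D,\partial D)$. The inclusion of this pair in $(\R^{a+q},H)$ induces an isomorphism on $\T$.
\end{proof}

\section{Adapted atlases}\label{atlas_section}
Let $K$ be a closed combinatorial $n$-manifold, $n\geq5$. We regard simplices as sets of vertices. We realise $|K|$ by barycentric coordinates $x=(x_v)$ in a vector space, which we give the maximum norm. Let $K_j$ be the $j$-skeleton and put $U_j=|K|\setminus K_j$.

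\begin{definition}
The \textbf{tangent cone} along a simplex $\sigma$ is
\[
C_\sigma=\Big\{x:\ \sum_v x_v=1,\quad x_v\geq0\text{ for }v\notin\sigma,\quad\sigma\cup\operatorname{supp}x\in K\Big\}.
\]
It contains the affine span $P_\sigma$ of $\sigma$. We put $d_\sigma(x)=\max_{v\notin\sigma}x_v$, which is comparable to the distance from $P_\sigma$.
\end{definition}

The open star $\st\sigma$ is open in both $|K|$ and $C_\sigma$. For $\sigma\subsetneq\tau$ and $c>0$ put
\[
O_{\sigma\tau}(c)=\{x\in C_\sigma:\ x_v>c\,d_\sigma(x)\text{ for all }v\in\tau\setminus\sigma\}.
\]
This set is open in both $C_\sigma$ and $C_\tau$. For fixed $c<1$ these sets cover $C_\sigma\setminus P_\sigma$.

Let $q=n-\dim\sigma$. The space $C_\sigma$ is the product of $P_\sigma$ with the infinite cone on the link of $\sigma$, which is a PL sphere. So there is a bi-Lipschitz PL homeomorphism
\[
J_\sigma:C_\sigma\to P_\sigma\times\R^q
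\]
which is the identity on $P_\sigma$ and commutes with translations along $P_\sigma$ and with dilations centred on $P_\sigma$.

Fix a linear map $u$ to $\R^2$ which sends the vertices to points in general position. Define a space $V_\sigma$ of translations of $P_\sigma$ as follows. If $q\leq2$ it consists of all translations, and if $q\geq3$ it consists of those in $\ker u$. Then $V_\sigma\subset V_\tau$ whenever $\sigma\subset\tau$. Let $a=\dim\sigma-\dim V_\sigma$. Fix affine coordinates $p=(t,s)$ identifying $P_\sigma$ with a Euclidean space $V_\sigma\times\R^a$, scaled so that the barycentric coordinates $p_v$ are $1$-Lipschitz. If $q\geq3$ then $a=\min(2,\dim\sigma)$, and therefore
\begin{equation}\label{budget}
a+q\geq5,\qquad ar<a+q\ \text{ for all }r<5/2.
\end{equation}

\begin{definition}
An \textbf{adapted atlas} is a family of homeomorphisms $G_\sigma:C_\sigma\to P_\sigma\times\R^q$, one for each simplex, such that:
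\begin{enumerate}[label=$(A_{\arabic*})$]
\item\label{A1} $G_\sigma$ is bi-Lipschitz, is the identity on $P_\sigma$, and commutes with $V_\sigma$.
\item\label{A2} For $\sigma\subsetneq\tau$ and $c>0$, the two transition maps between $G_\sigma$ and $G_\tau$ are smooth over $O_{\sigma\tau}(c)$. For each $k\geq1$ their $k$-th derivatives there are $O(d_\sigma^{1-k})$.
\end{enumerate}
The charts $G_\sigma|_{\st\sigma}$ define a smooth structure $\Sigma_G$ on $|K|$.
\end{definition}

\begin{thm}\label{atlas}
Every smooth structure on the topological manifold $|K|$ is concordant to $\Sigma_G$ for some adapted atlas $G$. The charts with $q\leq2$ can be chosen independently of the given structure.
\end{thm}

\subsection{The slice along a simplex}
Fix $\sigma$ with $q\geq2$. Suppose that charts satisfying \ref{A1} and \ref{A2} are given for all $\tau\supsetneq\sigma$. They define a smooth structure on $C_\sigma\setminus P_\sigma$. Write $J_\sigma=(t,w)$, with $t\in V_\sigma$ and $w=(s,y)\in\R^{a+q}$.

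\begin{lem}\label{slice}
The charts $G_\tau$ induce a smooth structure $\Sigma$ of bounded geometry on the quotient $H=(C_\sigma\setminus P_\sigma)/V_\sigma$. There is a map $\tilde t:C_\sigma\to V_\sigma$ such that $(\tilde t,w)$ is a homeomorphism which identifies $C_\sigma\setminus P_\sigma$ smoothly with $V_\sigma\times(H,\Sigma)$, and such that the following holds.

Let $g$ be a bi-Lipschitz homeomorphism of $\R^{a+q}$ which is the identity on $\R^a\times0$ and restricts to a bounded diffeomorphism $(H,\Sigma)\to(H,\std)$. Then $G_\sigma=(\tilde t,g\circ w)$ satisfies \ref{A1} and \ref{A2}.
\end{lem}
\begin{proof}
Let $x\in O_{\sigma\tau}(c)\cap O_{\sigma\tau'}(c)$. Then $\tau''=\tau\cup\tau'$ is a simplex. If $\tau\neq\tau''$, then $c\,d_\sigma(x)<d_\tau(x)\leq d_\sigma(x)$ and $x\in O_{\tau\tau''}(c)$, and similarly for $\tau'$. Passing through $G_{\tau''}$, we see that the transition map between $G_\tau$ and $G_{\tau'}$ has $k$-th derivative $O(d_\sigma^{1-k})$ at $x$.

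These charts commute with $V_\sigma$, so they descend to bi-Lipschitz charts of $H$. Restrict them to balls of radius comparable to $d_\sigma\asymp|y|$ and rescale. This gives the structure $\Sigma$ and its bounded geometry.

The function $t$ is Lipschitz, but it need not be smooth in the charts $G_\tau$. Take a cover of $H$ by such balls with bounded multiplicity, and a subordinate partition of unity $\psi_i$ whose $k$-th derivatives are $O(d_\sigma^{-k})$. Over the $i$-th ball let $t_i$ be the composition of $G_\tau$ with a fixed $V_\sigma$-equivariant affine projection to $V_\sigma$, plus a constant chosen so that $t_i=t$ at one point. Then $t_i-t$ is $V_\sigma$-invariant and uniformly Lipschitz, so it is $O(d_\sigma)$.

Put $\tilde t=\sum\psi_it_i$ off $P_\sigma$ and $\tilde t=t$ on $P_\sigma$. The difference $\tilde t-t=\sum\psi_i(t_i-t)$ is a Lipschitz function of $w$ which vanishes for $y=0$. This gives \ref{A1}. Over the $l$-th ball, $\tilde t-t_l=\sum\psi_i(t_i-t_l)$ is invariant and smooth, with $k$-th derivative $O(d_\sigma^{1-k})$. This gives the smooth product structure and the estimates for $G_\sigma G_\tau^{-1}$. The estimates for its inverse follow because it is bi-Lipschitz.
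\end{proof}

\subsection{Proof of Theorem \ref{atlas}}
Let $\Sigma^*$ be the given structure. We construct the charts by descending induction on the dimension of the simplex.

\underline{Hypothesis at stage $j$}: The charts for $\dim\sigma>j$ have been constructed, and the structure $\Sigma_j$ which they define on $U_j$ is concordant to $\Sigma^*|_{U_j}$.

\underline{Stage $n-3$}: For $q\leq1$ take $G_\sigma=J_\sigma$; the transition maps are affine. For $q=2$ we have $H=\R^2\setminus0$. Dilations act smoothly, freely and properly on $(H,\Sigma)$, with quotient a circle. So there is a diffeomorphism $g:(H,\Sigma)\to(H,\std)$ which commutes with dilations. By homogeneity it is bounded and bi-Lipschitz, and Lemma \ref{slice} gives $G_\sigma$.

The space $U_{n-3}$ deformation retracts to the dual $2$-skeleton. Hence $\T(U_{n-3})=0$ and the hypothesis holds.

\underline{From stage $j$ to stage $j-1$}: By Corollary \ref{extend} we may assume that $\Sigma^*=\Sigma_j$ on $U_j$. Let $\dim\sigma=j$, and identify $C_\sigma$ with $V_\sigma\times\R^{a+q}$ by $(\tilde t,w)$. The map $w$ gives homotopy equivalences
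\[
\st\sigma\to\R^{a+q},\qquad\st\sigma\setminus P_\sigma\to H.
\]
On $\st\sigma\setminus P_\sigma$, the structures $V_\sigma\times\Sigma=\Sigma^*$ and $V_\sigma\times\std$ both extend to the contractible set $\st\sigma$. So $\Delta(\Sigma,\std)=0$ in $\T(H)$. By Corollary \ref{extend}, $\Sigma$ has an extension $\Sigma^+$ to $\R^{a+q}$.

This extension can be changed by any element of $\T(\R^{a+q},H)$. Indeed, let $F=\{|y|\geq1\}$, so that $\T(H,F)=0$. Realise the element by a structure equal to $\Sigma^+$ near $F$, using Theorem \ref{ks}(1). Its restriction to $H$ is concordant to $\Sigma$ rel $F$, and Corollary \ref{extend} applies. We may therefore assume that
\[
\Delta(\Sigma^*,V_\sigma\times\Sigma^+)=0\in\T(\st\sigma,\st\sigma\setminus P_\sigma).
\]

By \eqref{budget}, Proposition \ref{fill} applies to $\Sigma^+$. Use the resulting map $g$ to define $G_\sigma$ as in Lemma \ref{slice}, and do this for all $j$-simplices. By excision, $\T(U_{j-1},U_j)$ is the direct sum of the groups $\T(\st\sigma,\st\sigma\setminus P_\sigma)$. Each component of $\Delta(\Sigma^*,\Sigma_{j-1})$ vanishes, so the two structures are concordant.

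Stage $-1$ is the statement of the theorem. \qed

\section{Folding}\label{fold_section}
Fix a non-integer $r>1$ and integers $a\geq0$, $q\geq2$ with $ar<a+q$. We again write $w=(s,y)\in\R^a\times\R^q$, and we put $T(\rho)=\{|y|\leq\rho\}$.

\begin{definition}
Let $F_i$ be a family of maps between Euclidean spaces, defined near points $z_i$. It is \textbf{controlled at the points $z_i$ at the scales $\delta_i$} if for some $c>0$ the maps
\[
\zeta\mapsto\delta_i^{-1}\big(F_i(z_i+\delta_i\zeta)-F_i(z_i)\big)
\]
are defined on $\{|\zeta|<c\}$ and are uniformly bounded in $C^r$ there.
\end{definition}

\begin{rem}
This property is preserved under composition, and under passing to comparable or smaller scales. The transition maps in \ref{A2} are controlled at the scale $d_\sigma$.
\end{rem}

\subsection{A single fold}
\begin{lem}\label{snake}
There is a constant $C_0\geq1$ with the following property. For $\mu,\ell\geq1$ and $0<\rho\leq1/C_0$ there is a diffeomorphism
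\[
S:(\R/\mu\ell\Z)\times\R\to(\R/\ell\Z)\times\R,
\]
isotopic to $(s,y)\mapsto(s/\mu,y)$, which maps $\{|y|\leq\rho\}$ into $\{|y|\leq C_0\mu\rho\}$ and satisfies $|\xi|\leq|DS\,\xi|\leq C_0|\xi|$ on $\{|y|\leq\rho\}$.
\end{lem}
\begin{proof}
Take a square wave with rounded corners in $(\R/\Z)\times(-1,1)$, of length $l_0$, which crosses $\{|y|\leq1/2\}$ in two vertical segments. Lengthen each of these segments by $2\mu$. The new curve has length $l_0+4\mu$ and lies in $\{|y|<\mu+1\}$. For some $\theta\in(0,1)$ independent of $\mu$, its normal exponential map is an embedding up to distance $\theta$, with singular values in $[1/2,2]$.

If $\rho\leq\theta/2$, there is a positive integer $k$ with $2\rho\leq\theta\ell/k\leq4\rho$. Pass to the $k$-fold cover and rescale by $\ell/k$. This gives a curve of length $\ell(l_0+4\mu)$ in $(\R/\ell\Z)\times\R$. Parametrise it by $s\in\R/\mu\ell\Z$ with constant speed, which lies in $[4,l_0+4]$. For $|y|\leq\rho$, let $S(s,y)$ be the point at signed normal distance $2y$ from the curve.

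The singular values of $S$ lie in $[1,2l_0+8]$, and its image lies in $\{|y|\leq12\mu\rho/\theta\}$. The curve is isotopic to the core circle, so the isotopy extension theorem extends $S$ as required.
\end{proof}

\begin{lem}\label{fold}
Let $b$ be a sufficiently large integer and put $L=b^{1/r}$. There is a smooth time-dependent vector field $\Xi$ on $\R^{a+q}$, which is $\Z^a$-periodic and supported in $T(1/2)$, whose time-one map $\Theta$ has the following property. The diffeomorphism $E=b\,\Theta$ satisfies
\begin{equation}\label{expand}
2|\xi|\leq|DE_w\,\xi|\leq L|\xi|\qquad\text{whenever }E(w)\in T(2).
\end{equation}
\end{lem}
\begin{proof}
Put $\lambda=b/L$ and $\mu=\lambda^{1/q}$. Start with the box $Q=(\R/\Z)^a\times[-2/b,2/b]^q$ and dilate it by $\lambda$. Then apply Lemma \ref{snake} once in each of the $aq$ pairs of coordinates $(s_i,y_l)$. Each application divides the length of one circle by $\mu$ and multiplies one half-width by $C_0\mu$.

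At the end all circles have length $1$, and all half-widths are equal to
\[
2C_0^a\mu^a\lambda/b=2C_0^a\,b^{(1-1/r)(a+q)/q-1}.
\]
The exponent is negative because $ar<a+q$. So for large $b$ every application of Lemma \ref{snake} is legitimate, and the composite $\Psi$ maps $Q$ into $\{|y|<1/4\}$. On $Q$ its singular values lie in $[\lambda,C_0^{aq}\lambda]$.

The embedding $\Psi|_Q$ is isotopic to the inclusion, so it extends to the end of a compactly supported ambient isotopy. Conjugate this isotopy by a diffeomorphism from $\R^q$ to $\{|y|<1/2\}$ which is the identity on $\{|y|\leq1/4\}$. Lift it to $\R^{a+q}$, and let $\Xi$ generate the inverse isotopy. If $E(w)\in T(2)$, the singular values of $DE_w$ lie in $[L/C_0^{aq},L]$. This gives \eqref{expand} for large $b$.
\end{proof}

\subsection{Folding at all scales}
Fix $b\geq8$ and $\Xi$ as in Lemma \ref{fold}, and let $D\geq1$ be a bound for $|\Xi|$. The map $w\mapsto b^{-k}\Theta(b^kw)$ moves points by at most $Db^{-k}$. Applying these maps for $k=0,\dots,i-1$ in turn gives $b^{-i}E^i$. So $\Phi=\lim b^{-i}E^i$ exists and is continuous, and
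\begin{equation}\label{tail}
|\Phi-b^{-i}E^i|\leq2Db^{-i}.
\end{equation}
Outside $T(1/2)$ the map $E$ is multiplication by $b$. Hence $\Phi(w)=b^{-i}E^i(w)$ as soon as $E^i(w)\notin T(1/2)$.

\begin{prop}\label{model}
The map $\Phi$ is injective.

Let $U$ range over a uniformly bounded family of continuous maps on $\R^{a+q}$ which is controlled, at the points with $y\neq0$, at the scale $\min(1,|y|)$. Then the maps $U\circ\Phi$ are uniformly bounded in $C^r(\R^{a+q})$.
\end{prop}
\begin{proof}
Suppose that $\Phi(w)=\Phi(w')$. If this point has $y\neq0$, then $b^{-i}E^i(w)=b^{-i}E^i(w')$ for large $i$, so $w=w'$. Otherwise both orbits stay in $T(1)$, and $|E^iw-E^iw'|\leq4D$ by \eqref{tail}. By \eqref{expand}, $E^{-1}$ is $\frac12$-Lipschitz on the convex set $T(2)$. So $|w-w'|\leq4D\cdot2^{-i}$ for all $i$, and again $w=w'$.

For the second statement we use Campanato's criterion \cite{Ca}. Let $F$ be bounded and continuous, and suppose that on each ball of radius $\delta<c$ it is within $A\delta^r$ of a polynomial of degree at most $\lfloor r\rfloor$. Then $\|F\|_{C^r}=O(A+\sup|F|)$.

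Fix $w$, and let $k\in\{0,1,\dots,\infty\}$ be the least index with $E^k(w)\notin T(1)$.

\begin{claim}
For finite $i\leq k$ and $m\geq1$ we have $|D^mE^i|\leq C_mL^{mi}$ on the ball $B(w,L^{-i})$, with $C_m$ independent of $w$ and $i$. If $i<k$, then $E^i$ maps this ball into $B(E^iw,1)$.
\end{claim}

If $E(z)\in T(1)$, then $|DE|\leq L$ on $B(z,1/L)$. Indeed, along a ray from $z$ the image moves at speed at most $L$ while it stays in $T(2)$, so it cannot leave $T(2)$ before time $1/L$.

Let $i<k$. By induction on $l\leq i$, the map $E^l$ sends $B(w,L^{-i})$ into $B(E^lw,L^{l-i})$ and satisfies $|DE^l|\leq L^l$ there. For $m\geq2$ and $l<i$, the chain rule and induction on $m$ give
\[
|D^mE^{l+1}|\leq L\,|D^mE^l|+O(L^{ml}).
\]
Since $L^m>L$, this implies $|D^mE^l|=O(L^{ml})$. The case $i=k$ follows from the case $i=k-1$, because all derivatives of $E$ are bounded. This proves the claim.

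Fix a small $c>0$ and consider the ball $B(w,\delta)$ with $\delta<c$.

\underline{Case $\delta<cL^{-k}$}: By the claim, $E^k$ maps $B(w,cL^{-k})$ into a small ball about $E^kw$, which misses $T(1/2)$. So $\Phi=b^{-k}E^k$ on $B(w,cL^{-k})$. The point $\Phi(w)$ has $|y|>b^{-k}$, so $U$ is controlled there at the scale $b^{-k}$. Using the claim again, we see that
\[
\zeta\mapsto b^k\big(U\Phi(w+L^{-k}\zeta)-U\Phi(w)\big)
\]
is uniformly bounded in $C^r$ on $\{|\zeta|<c\}$. Hence the Taylor polynomial of $U\Phi$ at $w$ approximates it on $B(w,\delta)$ with error $O(b^{-k}(L^k\delta)^r)=O(\delta^r)$.

\underline{Case $\delta\geq cL^{-k}$}: Here $k\geq1$. Let $i<k$ be the largest index with $L^{-i}\geq\delta$. Then $L^{-i}\leq L\delta/c$. By the claim and \eqref{tail}, the set $\Phi(B(w,\delta))$ has diameter at most
\[
(2+4D)\,b^{-i}=(2+4D)\,L^{-ri}=O(\delta^r).
\]
The maps $U$ are uniformly Lipschitz, since they are continuous and have bounded derivative off $\{y=0\}$. So $U\Phi$ is within $O(\delta^r)$ of a constant.
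\end{proof}

\section{Approximation by differentiable homeomorphisms}\label{main_section}
\begin{thm}\label{main}
Let $M,N$ be closed smooth manifolds of dimension $n\geq5$ and let $r<5/2$. Every homeomorphism $h:M\to N$ is a uniform limit of $C^r$ homeomorphisms that are isotopic to it.
\end{thm}

We may assume that $2<r<5/2$. Choose a smooth triangulation $M=|K|$. By Theorem \ref{atlas} there are adapted atlases $G$ and $G'$, with the same charts for $q\leq2$, such that $\Sigma_G$ is concordant to $\Sigma_M$ and $\Sigma_{G'}$ is concordant to $h^*\Sigma_N$. By Theorem \ref{ks}(2), concordant structures are related by diffeomorphisms arbitrarily close to the identity. By Theorem \ref{ek}, sufficiently close homeomorphisms are isotopic. So it suffices to approximate the identity map
\[
(|K|,\Sigma_G)\to(|K|,\Sigma_{G'})
\]
by $C^r$ homeomorphisms.

\subsection{Folding along a simplex}\label{taper}
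Let $\sigma$ be a simplex with $q\geq3$. By \eqref{budget}, the results of Section \ref{fold_section} apply to its pair $(a,q)$. Write points of $P_\sigma\times\R^q$ as $z=(p,y)=(t,w)$, and put $\omega(z)=\min_{v\in\sigma}p_v$. Given $0<c_1\leq1$ and $R\geq100D/c_1$, let
\[
W=\{|y|<c_1\omega\},\qquad W'=\{\omega>0,\ |y|\leq c_1\omega/10\}.
\]
The set $W$ is convex.

Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put
\[
\chi_k(p)=\prod_{v\in\sigma}\chi(b^kp_v/R).
\]
Let $\Theta_k$ be the time-one map of the vector field $\chi_k(p)\,b^{-k}\,\Xi(b^kw)$, whose $t$-component is zero. Define
\[
\varphi_\sigma=\lim_{k\to\infty}\Theta_k\circ\dots\circ\Theta_0,\qquad\Phi_k(t,w)=\big(t,b^{-k}\Phi(b^kw)\big).
\]

\begin{lem}\label{tapered}
The map $\varphi_\sigma$ is a homeomorphism, supported in the compact set $\{|y|\leq\omega/R\}$. Throughout the flows which define it, a point $z$ of this set moves by at most $2D\omega(z)/R$.

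Let $z_0\in W'$ and $\omega_0=\omega(z_0)$, and let $k$ be the least integer with $4Rb^{-k}\leq\omega_0$. Then
\begin{equation}\label{local}
\varphi_\sigma=\Phi_k\circ\Theta_{k-1}\qquad\text{on }B(z_0,c_1\omega_0/20).
\end{equation}
\end{lem}
\begin{proof}
The map $\Theta_l$ is supported in $\{\omega\geq Rb^{-l},\ |y|\leq b^{-l}\}$ and moves points by at most $Db^{-l}$. This gives uniform convergence and the statement about the support. If the $l$-th flow is the first one which moves $z$, then $b^{-l}\leq\omega(z)/R$. This gives the bound on the displacement.

It follows that points of $B(z_0,c_1\omega_0/20)$ stay in $B(z_0,c_1\omega_0/10)$, where $\omega_0/2\leq\omega\leq2\omega_0$. On the latter ball $\chi_l=1$ for $l\geq k$. Since $b\geq8$, we also have $\chi_l=0$ there for $l\leq k-2$. This proves \eqref{local}.

Suppose that $\varphi_\sigma(z)=\varphi_\sigma(z')$ with $z\neq z'$ and $\omega(z)\geq\omega(z')$. The set $\{|y|\leq\omega/R\}$ is invariant, so it contains both points. Then $|z-z'|\leq4D\omega(z)/R$, so $z\in W'$ and both points lie in the ball of \eqref{local} about $z$. This contradicts the injectivity of $\Phi$. By invariance of domain, a continuous injection with compact support is a homeomorphism.
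\end{proof}

\subsection{Proof of Theorem \ref{main}}
For $x\in|K|$, let $\delta_j(x)$ be the $(j+2)$-nd largest barycentric coordinate of $x$. The function $\delta_j$ is $1$-Lipschitz and vanishes exactly on $K_j$, and $\delta_j\leq\delta_{j-1}$. For $x\in U_j$, a \textit{leading $(j+1)$-simplex} of $x$ is one whose vertices carry the $j+2$ largest coordinates of $x$. Put
\[
N_\sigma(\gamma)=\big\{x\in|K|:\ d_\sigma(x)<\gamma\min_{v\in\sigma}x_v\big\}.
\]
We argue by descending induction on $j$.

\underline{Hypothesis at stage $j$}: For every $\varepsilon\in(0,1/10)$ there are a homeomorphism $f_j$ of $|K|$ and a number $\gamma\in(0,1/10)$ such that:
\begin{enumerate}[label=$(F_{\arabic*})$]
\item\label{F1} $|f_j(x)-x|\leq\varepsilon\,\delta_j(x)$.
\item\label{F2} The maps $G'_\tau f_jG_\tau^{-1}$ are controlled at the points $G_\tau(x)$ at the scales $\delta_j(x)$. Here $x$ runs over $U_j$ and $\tau$ runs over the leading $(j+1)$-simplices of $x$.
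\item\label{F3} If $\dim\sigma\leq j$, $\nu\in V_\sigma$ and the segment $[x,x+\nu]$ lies in $N_\sigma(\gamma)$, then $f_j(x+\nu)=f_j(x)+\nu$.
\end{enumerate}
Since $U_{-1}=|K|$ and $\delta_{-1}\leq1$, the map $f_{-1}$ will be the required approximation.

\underline{Stage $n-3$}: Take $f_{n-3}=\id$. Property \ref{F2} holds because $G_\tau=G'_\tau$ for $\dim\tau=n-2$.

\underline{From stage $j$ to stage $j-1$}: Let $\dim\sigma=j$, and use the notation of Subsection \ref{taper}. By \ref{A1}, the point $x=G_\sigma^{-1}(p,y)$ satisfies $|x-p|=O(|y|)$. Choose $c_1$ so small that
\begin{equation}\label{close}
|x-p|\leq\gamma\,\omega/10\qquad\text{on }W.
\end{equation}
Then $G_\sigma^{-1}(W)\subset N_\sigma(\gamma)$. On this set $\sigma$ is the only leading $j$-simplex, $\delta_{j-1}\asymp\omega$, and $\delta_j=d_\sigma\asymp|y|$. In particular these sets are disjoint for different $\sigma$.

So the maps $G_\sigma^{-1}\varphi_\sigma G_\sigma$ combine to a homeomorphism $\varphi$ of $|K|$ which fixes $K_{j-1}$. It is supported where $\delta_j=O(\delta_{j-1}/R)$ and moves points by $O(\delta_{j-1}/R)$, with constants independent of $R$. We take $R$ large and put
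\[
f_{j-1}=f_j\circ\varphi.
\]
Property \ref{F1} holds with $2\varepsilon$ in place of $\varepsilon$, which suffices because $\varepsilon$ is arbitrary.

\underline{Property \ref{F2}}: Let $x\in U_{j-1}$ have leading $j$-simplex $\sigma$, and put $z_0=G_\sigma(x)$. If $x\in U_j$, then $x$ has a leading $(j+1)$-simplex $\tau\supset\sigma$. By \ref{F1}, both $x$ and $f_j(x)$ lie in $O_{\sigma\tau}(1/2)$. Hence \ref{F2} at stage $j$, together with \ref{A2} for both atlases, shows that
\begin{equation}\label{off}
F=G'_\sigma f_jG_\sigma^{-1}\quad\text{is controlled at $G_\sigma(x)$ at the scale $\delta_j(x)$.}
\end{equation}

Suppose first that $z_0\notin W'$. By \ref{A1} we have $\delta_j(x)\geq c_2\delta_{j-1}(x)$, with $c_2>0$ independent of $R$. For large $R$, the map $\varphi$ is therefore the identity on a ball about $x$ of radius comparable to $\delta_{j-1}(x)$. So \eqref{off} gives the result.

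Now suppose that $z_0=(t_0,w_0)\in W'$. By \ref{F3}, \ref{A1} and the convexity of $W$,
\[
F(t,w)=(t,0)+U(w)\qquad\text{on }W
\]
for a continuous map $U$. By \eqref{off}, $U$ is controlled at the points with $y\neq0$ at the scale $|y|$. Let $k$ be as in Lemma \ref{tapered}. Now that $R$ is fixed, $b^{-k}\asymp\omega_0\asymp\delta_{j-1}(x)$. The map
\[
w\mapsto b^k\big(U(b^{-k}w)-U(w_0)\big)
\]
is defined on the ball about $b^kw_0$ of radius $b^kc_1\omega_0/10\asymp1$. Multiply it by a bump function which is supported in this ball and equals $1$ on nine tenths of it. As $z_0$ varies, we obtain a family which satisfies the hypothesis of Proposition \ref{model}.

Hence $F\circ\Phi_k$ is controlled at $\Theta_{k-1}(z_0)$ at the scale $b^{-k}$. The map $\Theta_{k-1}$ is controlled at the same scale, because after rescaling it is the time-one map of a field with uniformly bounded derivatives. By \eqref{local}, $F\circ\varphi_\sigma$ is controlled at $z_0$ at the scale $\delta_{j-1}(x)$.

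\underline{Property \ref{F3}}: Let $\dim\sigma'\leq j-1$, and consider a segment in $N_{\sigma'}(\gamma/2)$ parallel to $V_{\sigma'}$. On this set $\delta_{j-1}\leq d_{\sigma'}$, so for large $R$ the map $\varphi$ sends it into $N_{\sigma'}(\gamma)$. It remains to show that $\varphi$ commutes with translation along the segment.

The segment lies in a single open simplex. If it lies in $K_{j-1}$, it is fixed by $\varphi$. Otherwise we may argue locally, and we only need to consider points $x\in G_\sigma^{-1}(W)$ with $\dim\sigma=j$. Both $\sigma'$ and $\sigma$ carry the largest coordinates of $x$, so $\sigma'\subsetneq\sigma$. Since $V_{\sigma'}\subset V_\sigma$, the chart $G_\sigma$ and the fields $\Xi(b^kw)$ commute with $V_{\sigma'}$.

We check the cut-off functions. Let $v\in\sigma'$ and $v'\in\sigma\setminus\sigma'$. Then $x_v>20x_{v'}$. By \eqref{close} and Lemma \ref{tapered}, the inequality $p_v>2p_{v'}$ holds along the trajectories of all points near $G_\sigma(x)$. There the factor of $\chi_k$ indexed by $v$ equals $1$ wherever the factor indexed by $v'$ is nonzero. So $\chi_k$ depends only on the coordinates indexed by $\sigma\setminus\sigma'$, and $V_{\sigma'}$ does not change these. This proves \ref{F3} with $\gamma/2$ in place of $\gamma$, and completes the induction. \qed

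\begin{cor}\label{tori}
For every $n\geq5$ there is a closed smooth $n$-manifold $M$ which is not PL homeomorphic to $T^n$, but which admits $C^r$ homeomorphisms $M\to T^n$ and $T^n\to M$ for all $r<5/2$.
\end{cor}
\begin{proof}
In each dimension $n\geq5$ there are smoothable PL manifolds which are homotopy equivalent but not PL homeomorphic to $T^n$ \cite[Section 15A]{Wa}. They are homeomorphic to $T^n$ \cite{HW}. Apply Theorem \ref{main} in both directions.
\end{proof}

\section{The exponent $5/2$}\label{sharp_section}
Let $X$ be a smooth manifold homeomorphic to $S^1\times S^3$. Let $Y\subset X$ be a closed connected smooth hypersurface which generates $H_3(X;\Z)$, with the induced spin structure. The \textit{Rohlin invariant} of $X$ is $\operatorname{sign}(W)/8\bmod2$, where $W$ is any compact smooth spin manifold bounded by $Y$; see \cite{RS}.

\begin{thm}\label{sharp}
Let $f:M\to N$ be a $C^{5/2}$ homeomorphism between closed smooth manifolds of dimension at least five which is not isotopic to a PL homeomorphism.

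Then some smooth manifold homeomorphic to $S^1\times S^3$ has nonzero Rohlin invariant.
\end{thm}

The class $\kappa(f)$ is the image of $\Delta(\Sigma_M,f^*\Sigma_N)$ under $\TO\to\mathrm{TOP}/\mathrm{PL}=K(\Z/2,3)$. This definition makes sense in every dimension. It gives a relative class if $f$ is a $C^1$ diffeomorphism near a closed set. Under the hypothesis of the theorem, $\kappa(f)\neq0$ \cite{KS}.

By Thom's theorem on mod $2$ homology, there are a closed $3$-manifold $P$ and a smooth map $P\to N$ on which $(f^{-1})^*\kappa(f)$ is nonzero. Let $\xi\to P$ be a vector bundle complementary to the pullback of $TN$. Then $P$ embeds in $N\times\xi$ with trivial normal bundle. Restrict $f\times\id_\xi$ over a tubular neighbourhood of $P$. After renaming, we have a $C^{5/2}$ homeomorphism
\[
f=(p,g):M\to P\times\R^m,\qquad m\geq2,
\]
such that $\kappa(f)$ is nonzero on $Z=g^{-1}(0)$.

\subsection{Generic fibres}
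We write $\Hd^d$ for Hausdorff measure. We use Moreira's form of Sard's theorem \cite{Mo}: under a $C^r$ map from an $n$-manifold to a manifold of dimension greater than $k$, the set where the rank is at most $k<n$ has $\Hd^{k+(n-k)/r}$-null image.

\begin{lem}\label{generic}
After composing $f$ with a diffeomorphism isotopic to the identity, we may assume the following. If $C\subset Z$ is the set of critical points of $g$ in $Z$, then $dg$ has rank $m-1$ on $C$, and $\Hd^1(p(C))=0$.
\end{lem}
\begin{proof}
Embed $P$ in $\R^e$. For a linear map $A:\R^e\to\R^m$ put $g_A=g-Ap$. We show that for almost every pair $(A,y)$ the conclusion holds with $g_A-y$ in place of $g$. There are three kinds of critical points.

\underline{$dg_A$ has rank at most $m-2$}: We have $\dim M=m+3$ and $m-2+5/(5/2)=m$. So for each $A$, the values of $g_A$ at such points form a null set.

\underline{$df$ has rank at most $m-1$}: The image of these points under $f$ is $\Hd^{m+1}$-null, because $m-1+8/5<m+1$. By Eilenberg's inequality \cite[2.10.25]{Fe}, it meets almost every level set of $(p,y')\mapsto y'-Ap$ in an $\Hd^1$-null set.

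\underline{The remaining points}: Here $dg_A$ has rank $m-1$, and $df$ does not vanish on its four-dimensional kernel. So there is a vector $v$ with $dg_A(v)=0$ and $dp(v)\neq0$. Choose $v_1,\dots,v_{m-1}$ with independent images under $dg_A$, and extend all these vectors to constant fields in a chart. The $C^1$ function
\[
(x,A)\mapsto\det\big(dg_A(v_1),\dots,dg_A(v_{m-1}),dg_A(v)\big)
\]
vanishes at all critical pairs $(x,A)$, and its derivative in $A$ at the given pair is nonzero. So the nearby critical pairs lie in a $C^1$ hypersurface.

After permuting the coordinates of $\R^m$, there are $C^{5/2}$ coordinates $(t,w,A)$ near the given pair, with $t\in\R^{m-1}$ and $w\in\R^4$, in which $g_A=(t,\phi(t,w,A))$. We work in a small compact box; countably many such boxes suffice. The critical set is $\{\partial_w\phi=0\}$, and its $2\delta$-neighbourhood has volume $O(\delta)$. Divide the $w$-space into cubes of side $\delta$. The number of cubes which contain a critical point for given $(t,A)$ therefore has integral $O(\delta^{-3})$ over $(t,A)$.

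The trapezoid rule is exact for affine integrands. So for two critical points $w,w'$ with the same $(t,A)$ it gives
\[
|\phi(t,w,A)-\phi(t,w',A)|=O(|w-w'|^{5/2}).
\]
Thus the critical values coming from one cube lie in an interval of length $O(\delta^{5/2})$. Let $n_\delta(y,A)$ be the number of cubes which contain a critical point in $g_A^{-1}(y)$. Then
\[
\int\delta\,n_\delta(y,A)\,dy\,dA=O(\delta^{1-3+5/2})=O(\delta^{1/2}).
\]
By Fatou's lemma, $\liminf\delta\,n_\delta=0$ for almost every $(y,A)$. For such a pair these critical points form an $\Hd^1$-null set, and so does their image under $p$.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}
For $x\in C$ choose a line $\ell\subset\R^m$ complementary to the image of $dg_x$. Near $x$ there is a $C^2$ chart, with values in $\R^4\times\R^{m-1}$, in which $g\bmod\ell$ is the projection to $\R^{m-1}$.

The compact set $p(C)$ is $\Hd^1$-null. So it is totally disconnected, and in a chart of $P$ it misses almost every plane parallel to a coordinate plane. Using fine grids and rounding corners, we cover it by the interiors of finitely many disjoint smooth closed balls $D_i$. We take them so small that each $f^{-1}(D_i\times0)$ lies in one of the above charts. Let $P_0=P\setminus\bigcup\operatorname{int}D_i$.

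\underline{Straightening over $P_0$}: The map $g$ is a submersion along $Z\setminus C$. So near $f^{-1}(P_0\times0)$ there are $C^2$ product coordinates in which $f(z,y)=(f_y(z),y)$ with $z\in Z$. Theorem \ref{ek} gives a continuous family $\gamma_y$ of homeomorphisms of $P$, defined for small $y$, such that $\gamma_0=\id$ and $\gamma_yf_y=f_0$ near $f_0^{-1}(P_0)$.

Homeomorphisms of $3$-manifolds can be approximated by diffeomorphisms in the fine topology \cite{Mu}. So there is a homeomorphism $\beta$ of $P$, arbitrarily close to the identity, such that $\beta f_0$ is a $C^2$ diffeomorphism on $Z\setminus C$. Restrict to small $y$ and compose $f$ with $(p,y)\mapsto(\beta\gamma_y(p),y)$. This changes neither $g$ nor $\kappa(f)$, and the new map $f$ is a $C^2$ diffeomorphism over a neighbourhood of $P_0\times0$.

Consequently $\kappa(f)|_Z$ is a sum of relative classes on the balls $f^{-1}(D_i\times0)$. For one of them, say $B=f^{-1}(D\times0)$, the class in $H^3(B,\partial B;\Z/2)$ is nonzero.

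\underline{Reduction to dimension four}: In the chart containing $B$, the map $f$ has the form $(w,t)\mapsto(F_t(w),t)$. Here the $F_t$ are open embeddings of a neighbourhood of $B\subset\R^4$ in $P\times\ell$. The isotopy $(w,t)\mapsto(F_{\lambda t}(w),t)$, for $0\leq\lambda\leq1$, consists of $C^2$ embeddings near $\partial B$. So $F=F_0$ satisfies
\[
\kappa(F)\neq0\in H^3(B,\partial B;\Z/2).
\]
After a $C^1$-small perturbation near $\partial B$, we may assume that $F$ is a smooth diffeomorphism there.

\underline{Surgery}: Let $Q\cong\R^4$ be a standard neighbourhood of $D\times0$ in the image of $F$. Perform surgery in $Q$ on the unknotted sphere $\partial D\times0$, using a tubular neighbourhood on which $F^{-1}$ is smooth. By means of $F$, perform the same surgery on $\partial B\subset\R^4\subset S^4$. The result is a smooth manifold $X$. Topologically, this is the standard surgery inside a coordinate ball, so $X$ is homeomorphic to $S^1\times S^3$.

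In the surgered $Q$, the disc $D\times0$ is capped off to a smooth nonseparating $3$-sphere. A tubular neighbourhood of this sphere corresponds to an open set $V\subset X$ with a homeomorphism $e:V\to S^3\times\R$. The map $e$ is given by $F$ along $B$ and is a diffeomorphism near the cap. Hence $\kappa(e)\neq0$.

Choose a closed connected smooth hypersurface $Y\subset V$ which separates the two ends, and a compact connected smooth spin manifold $W$ bounded by $Y$. Use $e$ to compactify $V$ to $S^4$, and let $W'$ be the closure of one side of $Y$ in this sphere. Then $W\cup_YW'$ is a closed topological spin manifold. Its signature is that of $W$, because $W'$ embeds in $S^4$.

This manifold is smooth away from the added point. On a punctured ball about that point, its smooth structure differs from that of the ball by $\kappa(e)$. Its Kirby--Siebenmann invariant is the Mayer--Vietoris coboundary of $\kappa(e)$, and so is nonzero. For a closed topological spin $4$-manifold this invariant equals one eighth of the signature modulo $2$ \cite[Section 10.2B]{FQ}. Hence $\operatorname{sign}(W)\equiv8\pmod{16}$. \qed

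\begin{rem}\label{four}
If $f$ is $C^4$, the classical Sard theorem allows us to take $C=\emptyset$. The first step of the proof then gives $\kappa(f)=0$, which recovers the theorem of Scharlemann and Siebenmann in this setting.
\end{rem}

\end{document}
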